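\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[subsection]{Remark}
\newtheorem{defn}[subsection]{Definition}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\BB}{\mathbb B}
\newcommand{\LL}{\mathbb L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
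\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\newcommand{\ff}{\mathbf f}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[A point count characterizes Shimura curves]{A point count characterizes Shimura and Mumford curves in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Xia showed that a generically ordinary family of abelian varieties over a proper curve in odd characteristic comes from a Mumford curve if its isocrystal is an irreducible tensor product of isocrystals of rank two. We replace these hypotheses by a point count. In a non-supersingular abelian scheme over a proper curve of genus $g\ge2$ over $\F_{q^2}$, at most $(q-1)(g-1)$ rational fibres have Frobenius $\pm q$. We prove that equality forces the curve to be, up to an \'etale cover, the reduction of a Shimura curve. If there are no extra endomorphisms, the family is isogenous to the reduction of a Mumford family. Nothing further is assumed about the characteristic, the dimension, the Newton polygon or the monodromy. The statement about the curve holds for $F$-isocrystals of any rank.
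\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and the main result}
Over $\C$, Viehweg and Zuo \cite{VZ} recognize Shimura curves by a numerical condition, the maximality of the Higgs field. Xia \cite{Xia} asked for an intrinsic description of their reductions in characteristic $p$, and proved the following. Let $p>2$, and let $X\to C$ be a nonisotrivial, generically ordinary family of principally polarized abelian varieties of dimension $2^m$ over a proper curve. Suppose that its Dieudonn\'e isocrystal is irreducible and is a tensor product of $m+1$ isocrystals of rank two. Then the image of $C$ in the moduli space is a component of the reduction of a Mumford curve. If the Higgs field is also maximal, then $X$ is isogenous to a good reduction of a Mumford family.

Later criteria also start from information on the monodromy. This is so in \cite{Xia3,Xia4}. Krishnamoorthy \cite{Kr} starts from a local system of rank two, a versal Barsotti--Tate (BT) group and an \'etale correspondence. The work of Jiang \cite{Ji} and Broe--Jiang \cite{BJ} on the Mumford--Tate conjecture in characteristic $p$ goes through the possible monodromy groups, and leaves the Mumford type aside. We give a numerical criterion, in which the rank two structure is part of the conclusion.

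Let $p$ be any prime, $q=p^f$, $Q=q^2$, $k=\bar\F_p$ and $L=W(k)[1/p]$. Fix an isomorphism $\bar L\cong\C$. Let $C$ be a smooth proper geometrically connected curve of genus $g\ge2$ over $\F_Q$.

\begin{defn}
\begin{enumerate}[(a)]
\item A curve over $k$ is a \emph{good reduction of a Shimura curve} if it lifts to a smooth proper curve over the integers of a finite extension of $L$ whose complex fibre is the quotient of the upper half plane by a torsion-free arithmetic group.
\item Let $\cE$ be a convergent $F$-isocrystal on $C$ with coefficients in a finite extension of $\Q_p$. A point $s\in C(\F_Q)$ is \emph{scalar} if $F^{2f}$ acts on $\cE_s$ as a scalar.
\end{enumerate}
\end{defn}

For the Dieudonn\'e isocrystal of an abelian scheme $X\to C$, condition (b) says that the Frobenius endomorphism of $X_s$ is $\pm q$. Equivalently, $|X_s(\F_Q)|$ attains one of the two Weil bounds.

\begin{thm}\label{main}
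Let $X\to C$ be an abelian scheme whose generic fibre is not supersingular, and let $S$ be its set of scalar points. Then $|S|\le(q-1)(g-1)$.

Suppose that equality holds. Then $S$ is the whole supersingular locus, and some finite \'etale cover $C'$ of $C_k$ is a good reduction of a Shimura curve $\tilde C'$. Moreover:
\begin{enumerate}[(a)]
\item If the geometric generic fibre has endomorphism ring $\Z$, then its dimension is a power of $2$. There is a Mumford family on the generic fibre of $\tilde C'$ which has good reduction at the generic point of $C'$, and this reduction is isogenous to $X_{k(C')}$.
\item If $X$ has an ordinary fibre, then $q=p$, and $X_{C'}$ is isogenous to the special fibre of a polarized abelian scheme with maximal Higgs field over $\tilde C'/W(k)$.
\end{enumerate}
\end{thm}

The assertions about the curve do not need an abelian scheme.

\begin{thm}\label{isoc}
Let $\cE$ be a convergent $F$-isocrystal on $C$, of any rank, with coefficients in a finite extension of $\Q_p$. Assume that the underlying isocrystal is semisimple and that the generic fibre is not isoclinic. Let $G$ be the monodromy group of the isocrystal underlying $\mathcal{E}nd(\cE)$, with the coefficients forgotten. Then the set $S$ of scalar points satisfies $|S|\le(q-1)(g-1)$. If equality holds, then:
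\begin{enumerate}[(a)]
\item $\cE$ is isoclinic exactly at the points of $S$;
\item every simple factor of $G^\circ$ has type $A_1$;
\item a finite \'etale cover of $C_k$ is a good reduction of a Shimura curve, and so is $C_k$ itself if $G$ is connected.
\end{enumerate}
\end{thm}

\begin{rmk}
Up to isogeny and pullback, every family in Xia's theorem attains the bound of \ref{main} with $q=p$; see Section \ref{example}. The inequality in \ref{main} is a case of Ihara's bound for the points that split in an infinite unramified tower \cite{Ih83}. Ihara showed that Shimura curves attain it, and posed the converse lifting problem \cite{Ih79,Ih19}; compare Elkies's conjecture on optimal towers \cite{El}. Sheng and Zuo \cite{SZ} showed that good reductions of Mumford curves have $(q-1)(g-1)$ supersingular points. Theorem \ref{main} is a converse to these mass formulas.

We do not claim that the arithmetic group is a congruence subgroup. Nor do we prove the analogue of \ref{isoc} for arbitrary $\ell$-adic sheaves, since a scalar Frobenius is not known to stay semisimple in a crystalline companion.
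\end{rmk}

\subsection{Structure of the paper}
Sections \ref{shimura} and \ref{transport} recall Shimura curves and the parallel transport of an $F$-isocrystal. Section \ref{example} gives families that attain the bound.

In Section \ref{bound} we study the matrix entries of the transport from the largest slope to the smallest. Near a scalar point they are eigenfunctions of both partial Frobenii of $C\times C$. This gives a $p$-adic proof of the bound. When equality holds, it shows that these entries generate a valued field with residue field $k$. The use of Frobenius correspondences on $C\times C$ goes back to Weil and Ihara.

In Section \ref{structure} we deduce that the two endpoints of the transport can be moved together without changing these entries. Rescaling by Frobenius, in the spirit of Chai's rigidity theorem \cite{Ch}, we find that the curve is locally a one-dimensional formal group. This produces an isocrystal of rank two. Sections \ref{bound} and \ref{structure} are the new part of the proof.

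In Section \ref{Higgs} we construct a BT group with maximal Higgs field and lift the curve, following Xia \cite{Xia2} and Krishnamoorthy \cite{Kr}. In Section \ref{lifted} we lift Ihara's congruence relation and apply Margulis's theorems, as in \cite{Mo,Kr}. The appendix contains a local computation used in Section \ref{bound}.

\section{Shimura curves and Mumford families}\label{shimura}

Let $\mathsf F$ be a totally real field of degree $m+1$, and let $D$ be a quaternion division algebra over $\mathsf F$ split at exactly one real place. Then $PD^\times=D^\times/\mathsf F^\times$ embeds in $PGL_2(\R)$. A cocompact lattice $\Delta\subset PSL_2(\R)$ is \emph{arithmetic} if, up to conjugation, it is commensurable with the image of the units of an order in some such $D$. Its commensurator then lies in $PD^\times$. Each embedding $\tau$ of $\mathsf F$ in an algebraically closed field gives a two-dimensional representation $\rho_\tau$ of $D^\times$.

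The product $\bigotimes_\tau\rho_\tau$ descends to a homomorphism $\Nm:D^\times\to\Cor(D)^\times$, where $\Cor(D)$ is the corestriction of $D$ to $\Q$. Suppose that $m$ is even and $\Cor(D)=\End_\Q(V)$. Then $V$ has a symplectic form, which $\Nm(\gamma)$ multiplies by $N_{\mathsf F/\Q}\mathrm{nrd}(\gamma)$. Through the split place, each point of the upper half plane defines a polarized Hodge structure of weight one on $V$. If $\Delta$ is torsion-free and its projective action on $V$ lifts to $Sp(V)$, we get an abelian scheme of relative dimension $2^m$ over the quotient curve, up to isogeny. We call it a \emph{Mumford family} \cite{Mum,VZ}.

\begin{thm}[{Margulis \cite[Chapters VII and IX]{Mar}}]\label{Margulis}
Let $\Delta\subset PSL_2(\R)$ be a cocompact lattice, and let $\Lambda$ be a subgroup of its commensurator containing $\Delta$ with infinite index. Then $\Delta$ is arithmetic. Let $H$ be an adjoint absolutely simple group over a local field $k_1$ of characteristic zero. A homomorphism $\Lambda\to H(k_1)$ under which $\Delta$ has Zariski dense, unbounded image extends continuously to $PSL_2(\R)$.
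\end{thm}

\begin{lemma}\label{rigid}
In \ref{Margulis}, suppose that $\Lambda$ is finitely generated.
\begin{enumerate}
\item Let $H$ be an adjoint simple group over $\bar\Q_\ell$, and let $\rho:\Lambda\to H(\bar\Q_\ell)$ be a homomorphism with $\rho(\Delta)$ Zariski dense. Then $H=PGL_2$, and $\rho$ is conjugate to some $\rho_\tau$.
\item The elliptic elements of $\Lambda$ are Zariski dense in $PD^\times$, viewed as a group over $\Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The image of $\rho$ is defined over a finitely generated field. By \cite[Lemma 4.1]{Ti}, this field embeds in a local field in which $\rho(\Delta)$ is unbounded. The continuous extension forces that local field to be archimedean. Its differential maps $\mathfrak{sl}_2(\C)$ onto $\Lie H$, so it is an isomorphism.

(2) The group $\Lambda$ is dense in $PSL_2(\R)$. Among the Zariski closures of its intersections with neighbourhoods of $1$ there is a smallest one. This is an infinite $\Q$-subgroup normalized by $\Lambda$. As $\Lambda$ is Zariski dense in the $\Q$-simple group $PD^\times$, it is the whole group. Now translate by an elliptic element, and use that ellipticity is an open condition.
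\end{proof}

\section{The transport of an $F$-isocrystal}\label{transport}

The Dieudonn\'e isocrystal of an abelian scheme is pure, so its underlying isocrystal is semisimple \cite{DA1}. We therefore work in the setting of \ref{isoc}, and we may assume $S\ne\emptyset$. We normalize $\val(p)=1$ and $|\cdot|=p^{-\val}$.

\subsection{The monodromy group}
Put $\cF=\mathcal End(\cE)$, with coefficients restricted to $\Q_p$, and put $\Phi=F^{2f}$. The group $G$ is reductive, so it is the stabilizer of the horizontal tensors of $\cF$. These are fixed by $\Phi$, as one sees at a point of $S$. Hence $G$ is also the Tannakian group of $(\cF,\Phi)$. Its identity component is semisimple, and $\pi_0(G)$ corresponds to a finite \'etale cover of $C$ \cite{Cr,DA1}. The set $S$ splits completely in this cover, so passing to it does not change $|S|/(g-1)$. \emph{We assume from now on that $G$ is connected.}

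Let $K$ be an algebraic closure of $k(C)$. By Dieudonn\'e--Manin, $\cF_K=N\otimes_LW(K)[1/p]$ for an $F$-isocrystal $N$ over $k$. We regard $G$ as a Frobenius-stable subgroup of $GL(N)$. The slope grading is a nontrivial rational cocharacter $\nu$ of $G$. Write $\fg=\bigoplus\fg_\lambda$ for the graded Lie algebra. Let $U$ and $U^-$ be the unipotent subgroups with Lie algebras $\fu=\fg_{<0}$ and $\fg_{>0}$.

For an irreducible representation $V$ of $G_{\bar L}$, let $V_{\min}$ and $V_{\max}$ be the summands of smallest and largest slope. The $U$-translates of $V_{\max}$ span $V$, and those of $(V_{\min})^*$ span $V^*$. A \emph{corner function} is a function on $U$ of the form
\[
\phi(u)=\xi(u\eta),\qquad \eta\in V_{\max},\quad \xi\in(V_{\min})^*.
\]

\subsection{The transport}
For a perfectoid field $\Omega$ over $k$, let $B_\Omega$ be the completion of $W(O_\Omega)[1/p]$ for all Gauss valuations (the ring $B^+$ of \cite{FF}), with Frobenius $\varphi$. If $\Omega$ is the tilt $\cH^\flat$ of a field $\cH$, there is the usual map $\theta:B_\Omega\to\cH$, with $\theta[h]=h^\sharp$.

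A \emph{point} of $\Omega$ is a $k$-embedding $y:K\to O_\Omega$. Two points are \emph{close} if they agree modulo the maximal ideal $\mathfrak m$. Fix a separating element $t\in\F_Q(C)$. By Hensel's lemma, the points close to $y$ are the points $y+h$, for $h\in\mathfrak m$, determined by $t\mapsto y(t)+h$. For close points, the Taylor series of the connection converges to an isomorphism $\e(y,y')\in G(B_\Omega)$ from the fibre at $y'$ to the fibre at $y$. It commutes with Frobenius, and
\[
\e(y,y')\e(y',y'')=\e(y,y'').
\]

The universal case is $\Omega=K((x^{1/p^\infty}))$, with $y$ the inclusion and $y'=y+x$. Here we write $\BB$ for $B_\Omega$ and $\e(x)$ for $\e(y,y')$. The elements of $\BB$ are the series
\[
b=\sum_{n\in\Z[1/p]_{\ge0}}c_n[x]^n,\qquad c_n\in W(K)[1/p],
\]
with $\val(c_n)+nv\to\infty$ for every $v>0$. The Gauss valuations are $\val_v(b)=\min(\val(c_n)+nv)$. For irrational $v$ exactly one term attains the minimum. So $b\neq0$ has a \emph{leading term} $p^j[\alpha][x]^n$ with $\alpha\in K^\times$, and the residue field of $\val_v$ is $K$.

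If $b\ne0$ and $\varphi^r b=p^{r\lambda}b$, then
\begin{equation}\label{growth}
\val_v(b)=\lambda\log_pv+O(1),
\end{equation}
and convergence forces $b$ to be constant if $\lambda\le0$. Since $\e(0)=1$, it follows that $\e(x)\in U(\BB)$.

\begin{thm}[{\cite[Theorem 1.1.1]{DA2}, \cite[Theorem II]{DvH}}]\label{local}
Take a semisimple overconvergent $F$-isocrystal with constant Newton polygon on a smooth connected variety over a perfect field. The monodromy group of its restriction to the completed local ring at a closed point is the unipotent radical of the stabilizer of the slope filtration in the overconvergent monodromy group.
\end{thm}

\begin{prop}\label{dense}
The point $\e(x)$ is Zariski dense in $U$ over $W(K)[1/p]$. If $\cH$ is a complete algebraically closed extension of $L$ and $y$ is a point of $\cH^\flat$, then no nonzero element of $\cH[U]$ vanishes at $\theta\e(y,y+h)$ for all small $h$.
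\end{prop}

\begin{proof}
Let $U'$ be the Zariski closure of $\e(x)$. Its ideal is stable under Frobenius, so it is defined over $L$ by Dieudonn\'e--Manin. The second assertion holds for $U'$ in place of $U$. Indeed, a nonzero function on $U'$ gives a nonzero series in $h^\sharp$, and one term dominates when $\val(h)$ avoids a discrete set. Apply this twice to the cocycle identity for $y$, $y+h$, $y+h+h'$, first in $h'$ and then in $h$. We get $U'U'\subset U'$, so $U'$ is a subgroup.

Suppose that $U'\ne U$. As $U'$ is unipotent, Chevalley's theorem gives a tensor $\eta$ of $N$ fixed by $U'$ but not by $U$. Consider the horizontal section through $\eta$ on the residue disc of the tautological point of $C_K$. It is a power series over $W(K)[1/p]$ in $z=[t+x]-[t]$, and $\val_v(z)=v$ for $v<1$. Since $\e(x)\eta=\eta$, its Gauss norms stay bounded as $v\to0$. So it is a horizontal section over $W(K)[[z]][1/p]$. By \ref{local}, applied to the open Newton stratum of $C_K$, the group $U$ fixes $\eta$. This is a contradiction.
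\end{proof}

\section{Example}\label{example}

Let $\cG$ be a BT group of dimension $1$ and height $2f$ with an action of $W(\F_q)$, on a curve over an algebraically closed field of characteristic $p$. Its crystal is a sum $M_0\oplus\dots\oplus M_{f-1}$ of eigenspaces of rank two, which Frobenius permutes cyclically. Only one of them has a nontrivial Hodge filtration, so $M_0\otimes\dots\otimes M_{f-1}$ is again a Dieudonn\'e crystal.

\begin{prop}\label{converse}
Let $Y$ be a nonisotrivial polarized abelian scheme over a smooth proper curve $C_0$ over such a field. Suppose that its crystal is $M_0\otimes\dots\otimes M_{f-1}\otimes\cT$, with $\cT$ unit root. Then, after a finite \'etale cover, $Y$ is pulled back from an abelian scheme over a curve $C/\F_Q$ which attains the bound in \ref{main}.
\end{prop}

\begin{proof}
Fix $n\ge3$ prime to $p$. Let $\cA/\F_Q$ be the form of the moduli space of polarized abelian varieties with level $n$ in which Frobenius acts on the level structure by $q$. After an \'etale cover, $C_0$ maps to $\cA$. Let $C$ be the normalization of the image, $g$ its genus, and $d$ the degree of $C_0\to C$.

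For $c\in C_0$, the tensor construction gives a map $\Def(\cG_c)\to\Def(Y_c)$ from a formal disc, by \cite{dJ}. Its Higgs field is that of $\cG$ tensored with the identity, so it is maximal. Hence the map is a closed immersion, and it identifies $\Def(\cG_c)$ with the completion of $C$. Thus the family over $C$ has maximal Higgs field, which gives $\deg\omega_\cG=d(g-1)$. This number is positive because the Hodge line bundle is ample on $\cA$. The Hasse invariant of $\cG$ is a section of $\omega_\cG^{q-1}$, and it has a simple zero on the deformation space of a supersingular point. So $C$ has exactly $(q-1)(g-1)$ supersingular points.

At such a point, $F^{2f}/p$ is an isomorphism $\cG_c\to\cG_c^{(Q)}$. It induces the isomorphism $F^{2f}/q:Y_c\to Y_c^{(Q)}$, which respects the polarization and the level structure. By construction it carries the formal branch of $C$ to the conjugate branch. Hence the image of $C$ in $\cA$ is defined over $\F_Q$, and each supersingular point of $C$ is rational with Frobenius $q$.
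\end{proof}

By \cite[Section 5]{Xia}, a family as in Xia's theorem is isogenous to one as in \ref{converse} with $f=1$. For Mumford curves at primes of residue degree $f$, Sheng and Zuo \cite{SZ} establish a decomposition of the same shape on formal neighbourhoods.

\section{The bound and its equality case}\label{bound}

\subsection{Corners}
Let $E=W(\F_Q)[1/p](p^{1/e})$, where $e$ is a common denominator for the generic slopes of $\Phi$ on $\cF$. In this section an \emph{object} is an object of the $E$-linear Tannakian category generated by $(\cF,\Phi)$. Slopes are generic slopes of $\Phi$, and we extend the scalars of $\BB$ from $W(\F_Q)$ to $E$.

For an object $\cM$, put $V_a(\cM)=\cM_K^{\Phi=p^a}$. The sum of these spaces is an $E$-form of $\cM_K$, and $\Gamma=\Aut(K/\F_Q(C))$ acts continuously on each of them. If the slopes of $\cM$ lie in a given interval $[-a,b]$, its \emph{corner} $\beta(\cM)$ is the block of $\e(x)$ in $\Hom(V_b,V_{-a})\otimes\BB$.

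Take finitely many objects $\cM_i$ with slopes in $[-a_i,b_i]$, not all with zero corner. Take a lattice
\[
\cL\subset\bigoplus_i\Hom\bigl(V_{b_i}(\cM_i),V_{-a_i}(\cM_i)\bigr)
\]
stable under $\Gamma\times\Gamma$. For $j=0,1$, let $\beta_j$ be the coordinate vector of $(p^{ja_i}\beta(\cM_i))_i$ in a basis of $\cL$. For irrational $v$, the vector $\beta_j$ has a leading term $p^r[\alpha][x]^n$, where $\alpha=(\alpha_1,\alpha_2,\dots)$ is a nonzero vector over $K$. Write $n=n(\beta_j,v)$. For $c\in C(k)$ put
\[
o_c(\beta_j,v)=\min_i\ord_c(\alpha_i)+n\ord_c(dt).
\]
This does not depend on the extension of $\ord_c$ to $K$, because Galois conjugation changes $\beta_j$ by an automorphism of $\cL$. It does not depend on $t$, because $\alpha\,(dt)^n$ does not. The product formula, in a finite extension of $k(C)$ containing the $\alpha_i$, gives
\begin{equation}\label{product}
\sum_{c\in C(k)}o_c\le n(2g-2).
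\end{equation}
If equality holds, all nonzero $\alpha_i$ have the same divisor, so their ratios lie in $k$.

\subsection{Series on a bidisc}
Call a nonzero vector $\ff$ over $E[[t_1,t_2]]$ \emph{admissible} if $\ff(t,t+z)=\sum\ff_n(t)z^n$, where the $\ff_n$ have entries in $O_E[[t]][1/p]$ and $\val(\ff_n)+nv\to\infty$ for all $v>0$. For irrational $v$, its \emph{invariants at $v$} are the triple $(\val_v\ff,n,o)$. Here $\val_v\ff$ is the minimum of $\val(\ff_n)+nv$, the index $n$ attains it, and $o$ is the $t$-adic order of the reduction of $p^{-\val(\ff_n)}\ff_n$. Write $\ff[r_1,r_2]$ for the Gauss valuation of $\ff$ in which $t_i$ has valuation $r_i>0$.

The next lemma is proved in the appendix. It is where the scalar Frobenius enters.

\begin{lemma}\label{compare}
We have $o_c(\beta_j,v)\ge0$ for all $c$. For each $s\in S$ there are admissible vectors $\ff_{j,m}$, for $j,m\ge0$, with the following properties.
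\begin{enumerate}
\item With constants independent of $j$ and $m$,
\[
\ff_{j+1,m}[r_1,r_2]\ge\ff_{j,m}[Qr_1,r_2]-O(r_1+r_2),\qquad
\ff_{j,m+1}[r_1,r_2]\ge\ff_{j,m}[r_1,Qr_2]-O(r_1+r_2).
\]
\item For $j=0,1$ and large $m$, the invariants of $\ff_{j+m,m}$ at $v/Q^m$ are
\[
\bigl(\val_v\beta_j,\ \ Q^mn(\beta_j,v),\ \ Q^mo_s(\beta_j,v)+O(1)\bigr),
\]
uniformly for irrational $v$ in a compact subset of $(0,\infty)$.
\item If there is only one object, then $\ff_{j,m}=p^{ja+mb}\ff_{0,0}$. If $a_i=b_i$ for all $i$, then $\ff_{j,m}$ depends only on $j+m$.
\end{enumerate}
\end{lemma}

For real $q_1,q_2>1$ with $q_1q_2=Q$, put
\[
\kappa=\frac1{q_1-1}+\frac1{q_2-1},\qquad A_1=\frac{q_2}{(q_1-1)(q_2-1)},\qquad A_2=\frac{q_1}{(q_1-1)(q_2-1)}.
\]
By convexity $\kappa\ge2/(q-1)$, with equality only for $q_1=q_2=q$.

\begin{lemma}\label{lines}
Let $\ff$ be admissible, with invariants $(\val_v\ff,n,o)$ at $v=(1+\kappa)w$. Then
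\begin{align}
\ff[w,w]&\le\val_v\ff+(o-\kappa n)w,\label{first}\\
(o-\kappa n)w&\ge A_1\bigl(\ff[q_1w,w/q_2]-\ff[w,w]\bigr)+A_2\bigl(\ff[w/q_1,q_2w]-\ff[w,w]\bigr).\label{second}
\end{align}
\end{lemma}

\begin{proof}
The valuation $\ff[w,w]$ can be computed in the variables $(t,z)$. The monomial $t^oz^n$ then gives \eqref{first}.

Choose an entry of $\ff$ and a homogeneous part of it, of degree $d$ and valuation $j$, with $j+dw=\ff[w,w]$. Dividing by $p^j$ and reducing gives a nonzero binary form of degree $d$. Let $m_1,m_2,m_3$ be the multiplicities of $t_1$, $t_2$, $t_2-t_1$ in this form, so that $m_1+m_2+m_3\le d$. Then $\val_v\ff\le j+m_3v$, and \eqref{first} gives
\[
o-\kappa n\ge d-(1+\kappa)m_3\ge(1+\kappa)(m_1+m_2)-\kappa d.
\]
The monomials $t_1^{m_1}t_2^{d-m_1}$ and $t_1^{d-m_2}t_2^{m_2}$ give
\begin{align*}
\ff[q_1w,w/q_2]-\ff[w,w]&\le\bigl((Q-1)m_1-(q_2-1)d\bigr)w/q_2,\\
\ff[w/q_1,q_2w]-\ff[w,w]&\le\bigl((Q-1)m_2-(q_1-1)d\bigr)w/q_1.
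\end{align*}
Multiply these by $A_1$ and $A_2$ and add. The right side becomes $((1+\kappa)(m_1+m_2)-\kappa d)w$.
\end{proof}

\begin{prop}\label{ineq}
We have $|S|\le(q-1)(g-1)$. If equality holds, then $\nu$ is conjugate to $-\nu$ in $G$.
\end{prop}

\begin{proof}
Let $\cM$ be an irreducible object on which $\nu$ is nontrivial. Over $\bar E$ its constituents are Galois conjugates, so they have the same extreme slopes $-a<0<b$. By \ref{dense}, the corner of $\cM$ is nonzero. Put $q_1=Q^{b/(a+b)}$ and $q_2=Q^{a/(a+b)}$. We claim that
\begin{equation}\label{refined}
\kappa|S|\le2g-2.
\end{equation}
This implies the bound. In the case of equality it forces $a=b$ for every such $\cM$, which means that $\nu$ is conjugate to $-\nu$.

For $s\in S$ take $\ff=\ff_{0,0}$ in \ref{compare}. Put $h_s(w)=\ff[w,w]-(a+b)\log_Qw$ and $h=\sum_sh_s$. As $v$ runs through the irrational numbers of a compact interval, $\beta_0$ has only finitely many leading terms, all with $n>0$. So \eqref{first} and \ref{compare}(2),(3) show that $h(w)$ is bounded above as $w\to0$. By \eqref{second} and \ref{compare}(1),(3), the invariants of $\ff$ satisfy
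\[
(o-\kappa n)w\ge A_1\bigl(h_s(q_1w)-h_s(w)\bigr)+A_2\bigl(h_s(q_2w)-h_s(w)\bigr)-O(w).
\]
Suppose that \eqref{refined} fails. By \eqref{product} and \ref{compare}, the sum of the left sides over $s\in S$ is less than a negative constant for small $w$. Hence
\[
h(w)\ge\min\bigl(h(q_1w),h(q_2w)\bigr)+c_0
\]
for some $c_0>0$. This holds for a dense set of small $w$, so for all small $w$ by continuity. Iterating gives $h(w)\to\infty$, a contradiction.
\end{proof}

The constant in \eqref{refined} has the same form as the limit of the towers in \cite{BBGS}. \emph{From now on we assume $|S|=(q-1)(g-1)$.}

\begin{prop}\label{equality}
Suppose that $a_i=b_i$ for all $i$. For every $\cL$ and every irrational $v$, the nonzero entries of the leading coefficient of $\beta_0$ have ratios in $k$.
\end{prop}

\begin{proof}
Take $q_1=q_2=q$, so that $\kappa|S|=2g-2$. Put $v=(1+\kappa)w$ and $w_m=w/q^m$. Let $h_m$ be the sum over $s\in S$ of $\ff_{m,0}[w_m,w_m]$. Let $e_m$ be the sum over $s\in S$ of $(o-\kappa n)w_m$, formed with the invariants of $\ff_{m,0}$ at $v/q^m$.

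By \ref{compare}(2),(3), we have $e_m=e^{(j)}+O(q^{-m})$ for $m\equiv j\pmod 2$, where
\[
e^{(j)}=w_j\Bigl(\sum_{s\in S}o_s(\beta_j,v/q^j)-(2g-2)\,n(\beta_j,v/q^j)\Bigr)\le0.
\]
By \eqref{first}, the sequence $h_m$ is bounded above. By \eqref{second} and \ref{compare}(1),
\[
e_m\ge(A_1+A_2)(h_{m-1}-h_m)-O(q^{-m}).
\]
Summing over $m$ shows that $e^{(0)}=e^{(1)}=0$. So equality holds in \eqref{product} for $\beta_0$.
\end{proof}

\begin{thm}\label{residue}
Fix an irrational $v$. Let $\cH$ be a completed algebraic closure of the fraction field of $\BB$ for $\val_v$. There is a closed, algebraically closed subfield $\cK\subset\cH$ with residue field $k$ which contains $\phi(\e(x))$ for every corner function $\phi$.
\end{thm}

\begin{proof}
Let $\cA$ be the set of functions $\Gamma\times\Gamma\to\BB$ of the form
\[
\phi(\gamma)=\sum_i\xi_i\bigl(\gamma\cdot\beta(\cM_i)\bigr),
\]
where each $\cM_i$ has slopes in a symmetric interval $[-a_i,a_i]$ and the $\xi_i$ are $E$-linear forms. Corners are compatible with tensor products, so $\cA$ is an $E$-algebra. It is stable under translation. Put $\|\phi\|=\max_\gamma|\phi(\gamma)|$.

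Suppose that $|\phi_1(\gamma)|=|\phi_2(\gamma)|=\|\phi_1\|=\|\phi_2\|\ne0$ for some $\gamma$. Then $\phi_1(\gamma)/\phi_2(\gamma)$ has residue in $k$. To see this, apply \ref{equality} to the lattice whose dual is generated by the translates of the two linear forms together with a sufficiently small stable lattice.

We remove the maximality assumption by a Shilov boundary argument. Call a closed subset of $\Gamma\times\Gamma$ a boundary if every $|\phi|$ attains its maximum on it. By Zorn's lemma and compactness there is a minimal boundary $\Sigma$. After a translation, $1\in\Sigma$. Let $|\phi_1(1)|=|\phi_2(1)|\ne0$, and choose an open neighbourhood $\Sigma'$ of $1$ on which the leading terms of $\phi_1$ and $\phi_2$ are constant. As $\Sigma\setminus\Sigma'$ is not a boundary, some $\phi\ne0$ satisfies $|\phi|<\|\phi\|$ on it. Choose $\gamma\in\Sigma\cap\Sigma'$ with $|\phi(\gamma)|=\|\phi\|$. For large $j$, both $|\phi^j\phi_1|$ and $|\phi^j\phi_2|$ attain their maximum at $\gamma$. So $\phi_1(1)/\phi_2(1)$ has residue in $k$.

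Hence the field generated by the $\phi(1)$ has residue field contained in $k$. Let $\cK$ be the closure of its algebraic closure. It contains $\bar L$. By \ref{ineq}, the extreme slopes of every irreducible representation are opposite, so $\cK$ contains the values of all corner functions.
\end{proof}

\section{The structure of the monodromy group}\label{structure}

\subsection{Moving the endpoints}
Keep $\cK\subset\cH$ as in \ref{residue}. Teichm\"uller representatives embed $K((x^{1/p^\infty}))$ in $\cH^\flat$. This gives close points $y$ and $y'=y+x$ of $\cH^\flat$. By \ref{dense}, $u_0=\theta\e(y,y')=\e(x)$ is a generic point of $U$ over $\bar L$. An \emph{extension} of $\cH$ will mean a complete algebraically closed one. Under tilting, continuous embeddings over $\cK$ correspond to continuous embeddings over $\cK^\flat$, compatibly with $\theta$.

\begin{lemma}\label{flow}
For every $r'>0$ there is $r>0$ with the following property. For every extension $\cH_1$ of $\cH$ and every $\delta\in\cH_1^\flat$ with $\val\delta\ge r$, there is a continuous $\cK$-embedding $\varsigma:\cH\to\cH_1$ with $\varsigma y=y+\delta$ and $\varsigma y'=y'+\delta'$, where $\val\delta'>r'$.
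\end{lemma}

\begin{proof}
Let $\Omega_0\subset\cH^\flat$ be the closure of the compositum $\cK^\flat K$, and let $\Omega_1$ be the closure of its algebraic closure. Suppose that $x\notin\Omega_1$. For all small $h$, the substitution $x\mapsto x+h$ is an isometric embedding of $\Omega_1(x)$, and it extends to the completed algebraic closure. It fixes $y$ and $\cK^\flat$. Hence $\phi(u_0\,\theta\e(y',y'+h))=\phi(u_0)$ for all corner functions $\phi$. Some corner function is nonconstant, so this contradicts \ref{dense}. Thus $x\in\Omega_1$, and therefore $\Omega_1=\cH^\flat$.

The residue field of $\cK^\flat$ is $k$. So if $e_i\in K$ are linearly independent over $k$ and $a_i\in\cK^\flat$, then $|\sum a_iy_1(e_i)|=\max|a_i|$ for every point $y_1$. Hence $1\otimes(y+\delta)$ defines an isometric embedding $\Omega_0\to\cH_1^\flat$. It tends pointwise to the identity as $\delta\to0$. Choose $x_0$ algebraic over $\Omega_0$ with $\val(x-x_0)>r'$. By continuity of roots, for small $\delta$ the embedding extends to $\Omega_1$ with $\val(\varsigma x_0-x_0)>r'$. Then $\delta'=\delta+\varsigma x-x$ is as required.
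\end{proof}

\subsection{The smallest slope}
By Drinfeld--Kedlaya \cite[Theorem 1.1.5]{DK}, consecutive generic slopes of an indecomposable convergent $F$-isocrystal differ by at most $1$. Apply this to the irreducible representations whose extreme weight is a multiple of a fundamental weight. It shows that $\nu$ takes values in $[0,1]$ on the simple roots of a chamber containing it.

Fix $\mu\in(0,1]$ which is the smallest positive slope in the Lie algebra of some simple factor of $G^{\ad}_{\bar L}$. Let $H$ be the product of all simple factors with this smallest slope. It is defined over $L$ and stable under Frobenius. Let $U_H$ be the image of $U$ in $H$, and let $\fv$ be the part of slope $-\mu$ in $\Lie U_H$. Write $Z(y_1,y_2)$ for the $\fv$-component of $\log\e(y_1,y_2)$. In the universal case,
\[
Z(x)=\sum_na_n[x]^n,\qquad a_{pn}=Fa_n.
\]
By \ref{dense}, the $a_n$ span $\fv\otimes W(K)[1/p]$.

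\begin{lemma}\label{lower}
Suppose that $\mu<1$ or $\dim\fv\ge2$. There is $c>0$ such that $|\theta Z(y_1,y_1+h)|\ge c\,(\val h)^{-\mu}$ for every extension $\cH_1$, every point $y_1$ of $\cH_1^\flat$ and every nonzero $h\in\mathfrak m$.
\end{lemma}

\begin{proof}
Let $b\in\BB$ be a nonzero linear coordinate of $Z(x)$. If $v=\val h$ is not a break of the function $v\mapsto\val_v(b)$, then one term dominates. The value of $b$ at $h$ then has valuation $\val_v(b)=\mu\log_pv+O(1)$, by \eqref{growth}.

Let $\mu=d/r<1$, and choose $b$ with $\varphi^rb=p^db$. The valuation of the dominant coefficient is an integer. It increases at each break, and it increases by $d$ from $v$ to $p^rv$. So one of $v,pv,\dots,p^{r-1}v$ is not a break of $b$. Thus one of the coordinates $b,\varphi b,\dots,\varphi^{r-1}b$ gives the bound.

Let $\mu=1$. Choose two coordinates $b_1,b_2$ with $\varphi b_i=pb_i$ which are orthogonal over $\Q_p$ for one Gauss valuation with irrational parameter. The successive leading terms of $b_i$ have the form $p^j[\alpha_ix^{n_i}]^{1/p^j}$, for $j\in\Z$, and at a break exactly two consecutive ones dominate. We are done unless $b_1$ and $b_2$ have the same breaks. In that case we may scale by powers of $p$ so that $n_1=n_2$, and orthogonality gives $\alpha_1^{p-1}\ne\alpha_2^{p-1}$. The ratios of the two dominant terms of $b_1$ and of $b_2$ then have different residues. They cannot both be $-1$, so one of the $b_i$ gives the bound.
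\end{proof}

For a corner function $\phi(u)=\xi(u\eta)$ and $Z\in\fv$, write $\phi(Zu)=\xi(Zu\eta)$ and $\phi(uZ)=\xi(uZ\eta)$.

\begin{lemma}\label{injective}
For a sufficiently large finite list $\Theta$ of corner functions of $H$, the map $Z\mapsto\Theta(u_0Z)$ is injective on $\fv\otimes\cH$.
\end{lemma}

\begin{proof}
Since $\nu$ is conjugate to $-\nu$, the Bruhat decomposition gives $u_0=u_1nu_2$, where $u_1,u_2\in U^-$ and $n$ conjugates $\nu$ to $-\nu$. The map $u_0\mapsto u_2$ is birational, so $u_2$ is generic in $U^-$. Work in $H$, and let $Y$ be the part of slope $\mu$ in $\log u_2$. The group $U^-$ fixes $\xi$ and $\eta$, and $\xi\circ n$ lies in $(V_{\max})^*$. By the minimality of $\mu$,
\[
\xi(u_0Z\eta)=\xi(nYZ\eta)=\xi(n[Y,Z]\eta).
\]
If this vanishes for all corner functions of $H$, then $[Y,Z]\in\fg_0$ kills every $V_{\max}$, so $[Y,Z]=0$. Thus $Z$ is orthogonal to $[\fg_0,Y]$ for the Killing form. By Vinberg \cite{Vi}, the centralizer of $\nu$ has a dense orbit on each graded piece of nonzero degree. So $[\fg_0,Y]$ is the whole part of slope $\mu$ in $\Lie H$, and $Z=0$.
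\end{proof}

\begin{prop}\label{constant}
Suppose that $\mu<1$ or $\dim\fv\ge2$. There is $A\in\End_L(\fv)$ such that $\phi(Zu)=\phi(u\,AZ)$ for all $Z\in\fv$, all $u\in U_H$ and all corner functions $\phi$ of $H$.
\end{prop}

\begin{proof}
Take any list $\Theta$ as in \ref{injective}. For small $\delta,\delta'$ put
\[
u(\delta,\delta')=\theta\e(y+\delta,y'+\delta')=\theta\e(y,y+\delta)^{-1}\cdot u_0\cdot\theta\e(y',y'+\delta').
\]
By \eqref{growth} there is $\mu'>\mu$ such that in $H$, uniformly in $y_1$,
\begin{equation}\label{linear}
\theta\e(y_1,y_1+h)=1+\theta Z(y_1,y_1+h)+O\bigl((\val h)^{-\mu'}\bigr),\qquad
|\theta Z(y_1,y_1+h)|=O\bigl((\val h)^{-\mu}\bigr).
\end{equation}

\emph{Step 1: an implicit function.} Let $r'$ be large and $\val\delta\ge r'$. By \eqref{linear}, \ref{lower} and \ref{injective}, the map $\delta'\mapsto\Theta(u(\delta,\delta'))$ is injective on the disc $\val\delta'\ge r'$, over every extension. Choose a rational $r\geq r'$ as in \ref{flow}. Then for each $\delta$ with $\val\delta\ge r$, the equation
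\begin{equation}\label{leaf}
\Theta(u(\delta,\delta'))=\Theta(u_0)
\end{equation}
has exactly one solution in this disc, and it satisfies $\val\delta'>r'$.

Equation \eqref{leaf} defines a Zariski closed subspace of a perfectoid bidisc over $\cH$, which is affinoid perfectoid \cite[Section II.2]{Sch1}. A quasicompact, quasiseparated map of perfectoid spaces which is bijective on points with values in all algebraically closed affinoid fields is an isomorphism \cite[Lemma 5.4]{Sch2}. So the projection to the $\delta$-disc is an isomorphism. After tilting, the solution is therefore a convergent series $\delta'=\psi(\delta)$ in $(\delta/\varpi)^{1/p^\infty}$ with coefficients in the maximal ideal of $O_{\cH^\flat}$. Here $\val\varpi=r$.

Expanding \eqref{leaf} by \eqref{linear}, and using \ref{lower} and \ref{injective} again, gives $\val\psi(\delta)\ge c\val\delta$ for some $c>0$ and all small $\delta$. So all exponents of $\psi$ are at least $c$. The same expansion now gives
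\begin{equation}\label{approx}
\Theta\bigl(\theta Z(y,y+\delta)\,u_0\bigr)-\Theta\bigl(u_0\,\theta Z(y',y'+\psi(\delta))\bigr)=O\bigl((\val\delta)^{-\mu'}\bigr).
\end{equation}

\emph{Step 2: comparing coefficients.} Expand
\[
Z(y',y'+\psi(\delta))=\sum_ny'(a_n)[\psi(\delta)]^n=\sum_na'_n[\delta]^n.
\]
Only indices at most $n/c$ contribute to $a'_n$, and the corresponding coefficients have bounded denominators. So $a_n'\in\fv\otimes B^b$, where $B^b=W(O_{\cH^\flat})[1/p,1/[\varpi]]$. Also $a'_{pn}=(F\otimes\varphi)a'_n$.

Choose indices $n_i$ such that the $a_{n_i}$ form a basis. Define $M\in\End(\fv)\otimes B^b$ by $My(a_{n_i})=a'_{n_i}$. Its transform $M_j$ under the $(-j)$-th power of Frobenius sends $y(a_{n_i/p^j})$ to $a'_{n_i/p^j}$. Apply Cauchy's inequality to \eqref{approx} on the disc $\val\delta\ge p^j$. It shows that the coefficient of $(\delta^{n_i/p^j})^\sharp$ is $O(p^{-j\mu'})$. Since $\fv$ is isoclinic, the matrix of the basis $a_{n_i/p^j}=F^{-j}a_{n_i}$ has an inverse of norm $O(p^{j\mu})$. Hence
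\[
\Theta(Zu_0)-\Theta\bigl(u_0\,\theta(M_j)Z\bigr)\longrightarrow0\qquad\text{for all }Z\in\fv.
\]
By \ref{injective}, $\theta(M_j)$ converges to some $A$ with $\Theta(Zu_0)=\Theta(u_0\,AZ)$.

\emph{Step 3: the limit is constant.} The isocrystal $\End(\fv)$ has slope zero, so it has a basis fixed by Frobenius. Let $b\in B^b$ be a coordinate of $M$ in this basis. Then $\theta\varphi^{-j}(b)$ converges, so $b'=\varphi b-b$ satisfies $\theta\varphi^{-j}(b')\to0$. Suppose that $b'=\sum_{i\ge i_0}p^i[b_i]$ with $b_{i_0}\ne0$. The $b_i$ are bounded, so $|\theta\varphi^{-j}(b')|\to p^{-i_0}$, a contradiction. Thus $\varphi b=b$, that is, $b\in\Q_p$.

So $A\in\End_L(\fv)$. As $u_0$ is generic, the identity holds at every $u$. Enlarging $\Theta$ does not change $A$, by \ref{injective}.
\end{proof}

\begin{prop}\label{abelian}
We have $\Lie U_H=\fv$. Consequently $U$ is abelian, and the slopes of $\fu$ lie in $[-1,0)$.
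\end{prop}

\begin{proof}
If $\mu=1$, then $\fv$ generates $\Lie U_H$, by the bound on simple roots. This settles the case $\mu=\dim\fv=1$. In all other cases \ref{constant} applies.

Take an irreducible representation $V$ of $H$ with regular highest weight, and take $Z\in\fv$. Define $Z^*\in\End(V)$ by
\[
Z^*(u\eta)=u\,(AZ)\,\eta,\qquad u\in U_H,\quad\eta\in V_{\max}.
\]
This is well defined. Indeed, if $\sum u_i\eta_i=0$, then $\xi(u\sum u_i(AZ)\eta_i)=\xi(Zu\sum u_i\eta_i)=0$ for all $u$ and all $\xi\in(V_{\min})^*$. The map $Z^*$ commutes with $U_H$, has degree $-\mu$, and satisfies $\xi Z^*=\xi Z$ for these $\xi$.

The Cartan square $V^{(2)}\subset V\otimes V$ is generated under $U_H$ by its part of largest slope. On that part, $Z^*\otimes1+1\otimes Z^*$ acts as $AZ$. So this operator preserves $V^{(2)}$. Hence the one-parameter group generated by $Z^*$ preserves $\{\eta:\eta\otimes\eta\in V^{(2)}\}$, which is the cone over the full flag variety of $H$ by Kostant's theorem. The connected automorphism group of that variety is $H$ \cite{De}. Since $Z^*$ has degree $-\mu$, it follows that $Z^*\in\fv$.

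The weight is regular, so $\xi Z^*=\xi Z$ for all $\xi$ gives $Z^*=Z$. Thus $\fv$ is central in $\Lie U_H$. In each simple factor the centre of this nilradical is its part of smallest slope, and each simple factor of $H$ meets $\fv$. The proposition follows.
\end{proof}

\subsection{The formal group}
By \ref{abelian} and \cite[Chapter 4]{FF}, there is a formal BT group $\cU$ over $k$, of height $\dim\fu$ and dimension $-\deg\fu$, with functorial isomorphisms
\[
(\fu\otimes B_\Omega)^{\varphi=1}=\cU(O_\Omega).
\]
We recall two properties of $\theta$ on this space, for $\Omega$ algebraically closed. It is injective on the parts of slope in $(-1,0)$. On the part of slope $-1$ it is surjective, with a kernel that does not change under extension of $\Omega$.

\begin{prop}\label{dimone}
The group $\cU$ has dimension one.
\end{prop}

\begin{proof}
Let $z(x)\in\cU(K[[x^{1/p^\infty}]])$ correspond to $\log\e(x)$. As $U$ is abelian, the cocycle identity is additive. It gives $z(x+h)\equiv z(x)\pmod{h^{n_0}}$, where $n_0>0$ is the smallest exponent occurring in the coordinates of $z$. The coefficient of $h^{1/p^j}$ in $(x+h)^n$ is $x^{n-1/p^j}$ times the digit of $p^{-j}$ in the base $p$ expansion of $n$. So this digit vanishes for every exponent $n$ of $z$, whenever $p^{-j}<n_0$. Therefore $z$ is defined over $K[[x^{1/p^r}]]$ for some $r$. Its image is an integral formal curve $\mathcal Z\subset\cU_K$.

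By \ref{injective} and \ref{abelian}, the corner functions define a generically finite map on $U$. So $u_0\in U(\cK)$. By the two properties of $\theta$, every $\varsigma$ as in \ref{flow} fixes $\log\e(y,y')$. This says that
\[
z(x)+z(\delta)=z(x+\delta').
\]
Let $P$ lie in the ideal of $\mathcal Z$. The series $P(z(x_1)+z(x_2))$ vanishes at $(x,\delta)$ for all small $\delta$, so it is zero. Hence $\mathcal Z$ is stable under addition. It is also stable under $-1=\lim(p^j-1)$.

So $\mathcal Z$ is a reduced, hence smooth, formal subgroup of dimension one. It has finite height, since multiplication by $p$ is finite on $\cU$. It therefore comes from a subisocrystal $\fu'\subset\fu$, and $\log\e(x)\in\fu'\otimes\BB$. By \ref{dense}, $\fu'=\fu$.
\end{proof}

Let $\fh\subset\fg$ be the sum of the simple factors on which $\nu$ is nontrivial. We regard $\fg$ and $\fh$ as $F$-isocrystals of Lie algebras on $C$.

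\begin{thm}\label{sl2}
The algebra $J=\End(\fh)$ is a finite extension of $\Q_p$, say of degree $d$. The $F$-isocrystal $\fh$ has rank three over $J$ and is a form of $\mathfrak{sl}_2$. Its generic slopes are $-1/d$, $0$, $1/d$.
\end{thm}

\begin{proof}
By \ref{dimone}, $\fu$ is a simple isocrystal of slope $-1/h$, where $h=\dim\fu$. Let $d$ be the number of simple factors of $\fh_{\bar L}$. The horizontal endomorphisms of $\fh$ form a commutative algebra of dimension $d$ over $W(\F_Q)[1/p]$, on which $\Phi=1$. By Galois descent, $\dim_{\Q_p}J=d$. Since $J$ acts faithfully on $\fu$, it is a field. In particular the $d$ graded simple factors all have the same type.

Consider one factor, with abelian nilradical $\fu_i$. Since $\nu$ is conjugate to $-\nu$, it is of tube type. By the classification \cite{FK}, $\fu_i$ is one of the following: the $r\times r$ matrices, the symmetric $r\times r$ matrices, the alternating $2r\times2r$ matrices, a quadratic space of dimension at least three ($r=2$), or the Albert algebra ($r=3$). In each case the Levi subgroup has a semi-invariant of degree $r$ on $\fu_i$, unique up to scalars. We have $r<\dim\fu_i$ unless $\dim\fu_i=1$.

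These $d$ semi-invariants span a subisocrystal of $\mathrm{Sym}^r\fu^*$, of rank $d$ and slope $r/h$. So $dr/h$ is an integer, that is, $\dim\fu_i=h/d$ divides $r$. Hence $\dim\fu_i=1$ and $h=d$.
\end{proof}

\section{Maximal Higgs field}\label{Higgs}

Let $O$ be the ring of integers of $J$, with uniformizer $\pi$ and residue field of order $q_0$. An \emph{$O$-module} on a connected curve over $k$ will mean a BT group $\cG$ of dimension $1$ and height $2d$ with an action of $O$. Then $O$ acts on $\Lie\cG$ through a homomorphism $\iota:O\to k$. Let $\breve O$ be the corresponding completed maximal unramified extension of $O$. For liftings over $\breve O$-schemes, we require $O$ to act on the Lie algebra through the structure map. A fibre of $\cG$ is \emph{supersingular} if it is connected, and \emph{ordinary} otherwise. Write $\ad\cG$ for the $F$-isocrystal of traceless $J$-linear endomorphisms of its Dieudonn\'e isocrystal.

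Let $\mathcal D$ be the largest quotient of the covariant Dieudonn\'e bundle on which $O$ acts through $\iota$. It has rank two. On a proper curve it has degree zero, because it lifts to a bundle with connection in characteristic zero. Let $\mathcal D'$ be the kernel of $\mathcal D\to\Lie\cG$. The \emph{Higgs field} maps the tangent bundle to the line bundle $\mathcal Hom(\mathcal D',\Lie\cG)$, of degree $-2\deg\omega_\cG$. By Grothendieck--Messing theory \cite{Me}, local liftings of $\cG$ across a square-zero ideal form a torsor under this line bundle tensored with the ideal. So the Higgs field is \emph{maximal}, meaning an isomorphism, exactly where $\cG$ is the universal deformation of its fibre.

The coefficient of degree $q_0$ in the series $[\pi]$ is the Hasse invariant. It is a section of $\omega_\cG^{q_0-1}$, and it vanishes exactly at the supersingular points.

\begin{prop}\label{BT}
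On some finite \'etale Galois cover $C'$ of $C_k$ there is a generically ordinary $O$-module $\cG$ with nonzero Higgs field and $\ad\cG\cong\fh$.
\end{prop}

\begin{proof}
We use companions for irreducible objects with finite determinant, and the Chebotarev theorem for them \cite{Abe}. The object $\fh\otimes_J\bar\Q_p$ is irreducible and self-dual, of rank three and with trivial determinant. So its $\ell$-adic companion takes values in $SO_3=PGL_2$. A small open subgroup of the image lifts to $SL_2$. Take the crystalline companion of this lift. On a finite \'etale cover we obtain an $F$-isocrystal $\cV$ of rank two with trivial determinant and adjoint $\fh$. Its coefficients lie in a finite Galois extension $J'$ of $J$, which we take of even degree.

The conjugates of $\cV$ over $J$ are its twists by quadratic characters, so they become isomorphic on a further cover. Over $k$, twist $\cV$ by the constant object of rank one and slope $1/(2d)$. The generic slopes become $0$ and $1/d$. Fix a nonzero Frobenius-invariant vector in the geometric generic fibre. Normalize the isomorphisms between the conjugates by requiring them to respect this vector. They then form a descent datum, so $\cV$ descends to $J$.

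The slopes of $\cV$ lie in $[0,1]$, so it contains a Dieudonn\'e crystal (\cite[Theorem 2.6.1]{Ka}, \cite[Appendix A]{Xia}). The reflexive hull of the sum of its $O$-translates is an $O$-stable one. By de Jong's equivalence \cite{dJ}, it comes from a BT group $\cG$. Its dimension is the sum of the slopes, which is $1$.

The Hasse invariant is nonzero and vanishes above $S$, so $\deg\omega_\cG>0$. If the Higgs field is zero, then the Hodge filtration is horizontal. Its preimage in the crystal is then a Dieudonn\'e crystal whose Frobenius pullback is isomorphic to the given one, as in \cite[Theorem 6.1]{Xia2}. So $\cG=\cG_1^{(p)}$ for an isogenous $O$-module $\cG_1$ with $\deg\omega_{\cG_1}=\deg\omega_\cG/p$. This can happen only finitely often.
\end{proof}

\begin{lemma}\label{unique}
Let $\cG_1,\cG_2$ be generically ordinary $O$-modules with nonzero Higgs fields on a smooth connected curve over $k$. Every $J$-linear isomorphism of Lie algebras $\ad\cG_1\cong\ad\cG_2$ is induced by an isomorphism $\cG_1\cong\cG_2\otimes\chi$, where $\chi$ is a lisse $O$-sheaf of rank one.
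\end{lemma}

\begin{proof}
The two isocrystals of rank two differ by a unit root twist of rank one, which comes from some $\chi$. After twisting, \cite{dJ} gives a quasi-isogeny $\alpha:\cG_1\to\cG_2$.

Complete at a general closed point, with coordinate $t$. There $\cG_i$ is an extension of $J/O$ by a constant one-dimensional formal group $\cG_i^0$. The extension class $z_i\in\cG_i^0(k[[t]])$ has order one in $t$. Let $\alpha^0$ and $\alpha^{\mathrm{et}}\in J^\times$ be the maps induced on the connected and \'etale parts. After scaling $\alpha$ to an isogeny, we have $\alpha^0z_1=\alpha^{\mathrm{et}}z_2$. Comparing orders in $t$ shows that $\alpha^0/\alpha^{\mathrm{et}}$ has degree one. As the formal groups have dimension one, it is an isomorphism.

So $\alpha/\alpha^{\mathrm{et}}$ is an isomorphism over $k[[t]]$. The locus where a quasi-isogeny is an isomorphism is a closed subscheme, so it is the whole curve.
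\end{proof}

\begin{thm}\label{maximal}
We have $q_0=q$. The Higgs field of $\cG$ is maximal everywhere, and the supersingular locus of $\cG$ is the preimage of $S$.
\end{thm}

\begin{proof}
Let $g'$ be the genus of $C'$. The Hasse invariant vanishes at the $(q-1)(g'-1)$ points above $S$, and the Higgs field is nonzero. Hence
\[
(q-1)(g'-1)\le(q_0-1)\deg\omega_\cG\le(q_0-1)(g'-1).
\]
It suffices to prove $q\ge q_0$.

Conjugate $(C',\cG)$ by the $Q$-th power automorphism of $k$. The conjugate module again has adjoint $\fh$, because $\fh$ and the action of $J$ are defined on $C$. Apply \ref{unique} on the fibre product of the two covers. For $s'\in C'$ above $s\in S$, we get an isomorphism $\cG_{s'}^{(Q)}\cong\cG_{s'}$ which induces the descent datum of $\fh_s$. Its composite with the relative Frobenius is an endomorphism of $\cG_{s'}$ of degree $Q$. This endomorphism acts on $\fh_s$ through $\Phi_s=1$, so it lies in $O$. Thus $Q$ is a power of $\deg[\pi]=q_0^2$.
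\end{proof}

If $\cE$ is isoclinic at a point, then so is $\fh$, and $\cG$ is supersingular above that point. This proves \ref{isoc}(a).

\begin{prop}\label{lift}
The pair $(C',\cG)$ has a unique lifting $(\tilde C',\tilde\cG)$ to $\breve O$. Let $\tilde\Pi$ be a proper $\breve O$-scheme with special fibre $\Pi$. A map $\Pi\to C'$, together with a lifting to $\tilde\Pi$ of the pullback of $\cG$, comes from a unique map $\tilde\Pi\to\tilde C'$.
\end{prop}

\begin{proof}
This is the argument of \cite{Xia2}. Suppose that the pair is lifted modulo $\pi^n$. Locally it lifts modulo $\pi^{n+1}$. Since the Higgs field is maximal, the infinitesimal automorphisms of a local lifting of the curve act simply transitively on the liftings of the module. So two local liftings of the pair are uniquely isomorphic, and they glue. In the same way, the local liftings of a map to $C'$ correspond bijectively to the local liftings of the pulled back module. Grothendieck's existence theorem algebraizes both constructions.
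\end{proof}

By \ref{unique}, the deck transformations of $C'\to C_k$ preserve $\cG$ up to twist. So they lift to $\tilde C'$. They act freely, and the quotient is a smooth lifting of $C_k$.

\section{The lifted curve}\label{lifted}

\subsection{The congruence relation}
Let a superscript $\sigma$ denote conjugation by the $q$-th power automorphism of $k$. As $q_0=q$, it does not change $\iota$. Let $\tilde C''$ be the lifting of $C''=C'^\sigma$ defined by $\cG^\sigma$.

The $O$-lines in $\tilde\cG[\pi]$ form an \'etale cover of degree $q+1$ of the generic fibre of $\tilde C'$. Let $\tilde\Pi_0$ be the normalization of $\tilde C'$ in it. Its structure depends only on the universal deformations of the fibres of $\cG$, and is known from modular and Shimura curves of level $\Gamma_0(\pi)$ \cite{DR,Ja}. The universal line extends to a finite flat subgroup $\cN$. The special fibre $\Pi_0$ is reduced, and consists of two smooth curves crossing transversally above the supersingular points:
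\begin{itemize}
\item a copy of $C'$, on which $\cG/\cN$ is the pullback of $\cG^\sigma$ under $F^f:C'\to C'^\sigma$;
\item a copy of $C'^{\sigma^{-1}}$, mapping to $C'$ by $F^f$, on which the quotient map is $\pi/F^f$ and $\cG/\cN=\cG^{\sigma^{-1}}$.
\end{itemize}

We have $C_k^\sigma=C_k^{\sigma^{-1}}$. The first component maps to this curve through $F^f$, and the second maps to it by projection. The two maps agree at the crossings, because the points of $S$ are $\F_Q$-rational. Pull back the cover $C''\to C_k^\sigma$ to $\Pi_0$, and let $\Pi$ be a connected component. It lifts to a finite \'etale cover $\tilde\Pi$ of $\tilde\Pi_0$. We have maps $p_1:\tilde\Pi\to\tilde C'$ and $p_2:\Pi\to C''$.

\begin{prop}\label{arithmetic}
The map $p_2$ lifts to $\tilde\Pi\to\tilde C''$, and the complex fibre of $\tilde C'$ is a Shimura curve.
\end{prop}

\begin{proof}
On each irreducible component of $\Pi$, there is an isomorphism $\cG/\cN\cong p_2^*\cG^\sigma\otimes\chi$ inducing the natural identification of adjoint isocrystals. This is clear above the first component, and follows from \ref{unique} above the second. At a crossing above $s\in S$, the two identifications of the adjoints differ by $\Phi_s=1$. So the two isomorphisms differ by a unit of $O$. Glue the sheaves $\chi$ by these units. Then $\cG/\cN\cong p_2^*\cG^\sigma\otimes\chi$ on all of $\Pi$. The sheaf $\chi$ lifts to $\tilde\Pi$, so $p_2$ lifts by \ref{lift}.

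The generic fibre of $\tilde\Pi$ is geometrically connected, since $\Pi$ is connected and reduced. On it $p_1$ is \'etale. The finite maps $p_1$ and $p_2$ have the same degree, and their targets have the same genus. So $p_2$ is also \'etale there, by Riemann--Hurwitz. Uniformizing gives cocompact lattices $\Delta_1$ and $\Delta_2$ for $\tilde C'$ and $\tilde C''$, with a common subgroup $\Delta_0$ of finite index for $\tilde\Pi$. Let $\Lambda\subset PSL_2(\R)$ be the group they generate. It commensurates $\Delta_1$.

If $[\Lambda:\Delta_1]$ were finite, the orbits of the correspondence would have bounded size. By specialization the same would hold over $k$. But going from $C'$ to $C''$ along a component of the first kind, and back along one of the second kind, covers the $Q$-Frobenius of $C$. Its orbits on $C(k)$ are unbounded. So the index is infinite, and $\Delta_1$ is arithmetic by \ref{Margulis}.
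\end{proof}

This proves \ref{isoc}(c). Let $D/\mathsf F$ be the quaternion algebra of $\Delta_1$.

\subsection{The monodromy}\label{monodromy}
Let $\LL$ be a lisse $\bar\Q_\ell$-sheaf on $C$ with trivial Frobenius at every point of $S$. We allow $\ell=p$. Its geometric and arithmetic monodromy groups agree; call this group $G_\LL$. The relative Frobenius gives an isomorphism $p_1^*\LL\cong p_2^*\LL^\sigma$ on each component of $\Pi$. These agree at the crossings, so the isomorphism lifts to $\tilde\Pi$. It is compatible with morphisms and tensor products. Hence the monodromy of $\Delta_1$ extends to a homomorphism
\[
\rho:\tilde\Lambda=\Delta_1*_{\Delta_0}\Delta_2\longrightarrow G_\LL.
\]

Pass to the subgroup of finite index that maps to $G_\LL^\circ$, and project to an adjoint simple quotient $H$. Every subgroup of finite index in $\Delta_1$ has Zariski dense image there. An element of the kernel of $\tilde\Lambda\to\Lambda$ centralizes such a subgroup, so it dies in $H$. By \ref{rigid}(1), $H=PGL_2$ and the map to $H$ is some $\rho_\tau$.

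The complement of $\fh$ in $\fg$ is unit root. So it corresponds to a lisse $\Q_p$-sheaf with the same monodromy group \cite{Cr}, and the above applies to it. Together with \ref{sl2}, this proves \ref{isoc}(b). The proof of Theorem \ref{isoc} is complete.

\subsection{Proof of \ref{main}(a)}
Let $\ell\ne p$ and $\LL=\End(V_\ell X)$. By the theorem of Zarhin and Mori \cite[XII.2.5]{MB}, the projective representation $V_\ell X$ of $G_\LL^\circ$ is absolutely irreducible. By \ref{monodromy}, on a subgroup of finite index in $\tilde\Lambda$ it is projectively equivalent to $\bigotimes_\tau\mathrm{Sym}^{n_\tau}\rho_\tau$, for some $n_\tau\ge0$.

Suppose that $\gamma\in\tilde\Lambda$ has a fixed point in the upper half plane. Writing $\gamma$ as a word in $\Delta_1$ and $\Delta_2$ gives a closed chain of points of the correspondence. The element $\rho(\gamma)$ is conjugate to the composite of the isomorphisms of fibres along this chain. After specialization, each of these is induced by a Frobenius isogeny or its inverse. So $\rho(\gamma)$ is induced by a quasi-isogeny of a fibre of $X$ to itself, and its trace on $\LL$ is rational. By \ref{rigid}(2), the character of $\End(\bigotimes_\tau\mathrm{Sym}^{n_\tau}\rho_\tau)$ is defined over $\Q$. Hence all $n_\tau$ equal one integer $n\ge1$.

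The connected monodromy group and its tautological representation are the same for $\cE$ as for its $\ell$-adic companion \cite[Theorem 1.2.1]{DA1}. By \ref{sl2}, $\nu$ is nontrivial on $d$ simple factors, and takes the value $1/d$ on the positive root of each. So the extreme generic slopes of $\cE$ differ by $n$. Hence $n=1$, and $X$ has relative dimension $2^m$, where $m+1=[\mathsf F:\Q]$. Since $V_\ell X$ is symplectic, $m$ is even.

We now have an isomorphism of algebras $\Cor(D)\otimes\bar\Q_\ell\cong\End(V_\ell X)\otimes\bar\Q_\ell$ which is equivariant for a subgroup of finite index in $\Delta_1$. By Schur's lemma it is unique. So it is $\Delta_1$-equivariant and defined over $\Q_\ell$. Thus $\Cor(D)$ splits at every $\ell\ne p$. It splits at infinity because $m$ is even. By reciprocity, $\Cor(D)=\End_\Q(V)$.

Let $\gamma\in D^\times$ represent an element of $\Delta_1$. That element acts symplectically on $V_\ell X$, by a $\Q_\ell$-multiple of $\Nm(\gamma)$. So $N_{\mathsf F/\Q}\mathrm{nrd}(\gamma)$ is a square in $\Q_\ell$ for all $\ell\ne p$, hence in $\Q$. The action of $\Delta_1$ on $V_\ell X$ therefore comes from a homomorphism to $Sp(V)$. This defines a Mumford family $A$ on $\tilde C'_{L'}$, for some finite extension $L'$ of $L$.

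The sheaf $V_\ell A$ is geometrically isomorphic to the lifting of $V_\ell X$. Both are symplectic, so they differ by a character of order at most two of the Galois group of $L'$. We enlarge $L'$ to kill it. By the N\'eron--Ogg--Shafarevich criterion, $A$ has good reduction $\bar A$ at the generic point of $C'$, and $V_\ell\bar A\cong V_\ell X$ over $k(C')$. For the same reason, this isomorphism is Galois equivariant over some finite field of constants. By \cite[XII.2.5]{MB}, $\bar A$ is isogenous to $X_{k(C')}$. \qed

\subsection{Proof of \ref{main}(b)}
The generic slopes of $\cF$ are $0$ and $\pm1$. So $d=1$, $O=\Z_p$, and $q=p$ by \ref{maximal}. The Lie algebra $\fh$ acts on $\cE$. Since the generic slopes of $\cE$ are $0$ and $1$, only the standard representation occurs. Thus on $C'$ we have $\cE\cong\cV\otimes\cT$, where $\cV$ is the isocrystal of $\cG$ and $\cT=\mathcal Hom_\fh(\cV,\cE)$ is unit root. By \cite{dJ}, $X_{C'}$ is isogenous to an abelian scheme $Y$ with $Y[p^\infty]=\cG\otimes\mathbb T$, for a lisse $\Z_p$-sheaf $\mathbb T$. By Serre--Tate theory, $\tilde\cG\otimes\mathbb T$ defines a formal lifting of $Y$ over $\tilde C'$, with maximal Higgs field.

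By \ref{unique}, the dual of $\cG$ is a twist of $\cG$. This isomorphism lifts, by the uniqueness in \ref{lift}. So a polarization of $Y$ induces a map $\cG\otimes\mathbb T\to\cG\otimes\mathbb T'$ for some $\mathbb T'$. It comes from a map $\mathbb T\to\mathbb T'$, because $\fh$ has no unit root subquotient. Hence the polarization lifts, and the formal abelian scheme is algebraic. \qed

\appendix
\section{Coordinates on a residue disc}

We prove Lemma \ref{compare}. Let $s\in S$, and take $t$ to be a uniformizer at $s$, with the Frobenius lifting $t\mapsto t^Q$. Near $s$, the object $\cM_i$ is a free module $M_i$ over $O_E[[t]][1/p]$. Let $\Phi_i(t)$ be its Frobenius matrix and $T_i(t_1,t_2)$ its Taylor matrix. The latter is admissible because $\cM_i$ is convergent.

Put $Y_i(t)=T_i(t,0)$. Then $T_i=Y_i(t_1)Y_i(t_2)^{-1}$. Since $\Phi_i(0)=1$, we have $Y_i(t)=\Phi_i(t)Y_i(t^Q)$. Therefore
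\[
\Phi_i(t_1)\,T_i(t_1^Q,t_2)=T_i(t_1,t_2)=T_i(t_1,t_2^Q)\,\Phi_i(t_2)^{-1}.
\]
Regard $T=(T_i)$ as a section of $M=\bigoplus M_i\boxtimes M_i^\vee$. Let $\Psi_1$ and $\Psi_2$ be the partial Frobenii of $M$, multiplied on the $i$-th summand by $p^{a_i}$ and $p^{b_i}$ respectively. They are semilinear for $\varphi_1:t_1\mapsto t_1^Q$ and $\varphi_2:t_2\mapsto t_2^Q$. The identities above give
\[
T_{j,m}:=(p^{ja_i+mb_i}T_i)_i=\Psi_1^j\Psi_2^mT.
\]

\emph{A stable lattice.} Let $\cO=O_E[[t_1,t_2]][1/t_1t_2]$, with $p$-adic completion $\hat\cO$. After this normalization, $M_i$ and $M_i^\vee$ have nonnegative slopes. Over the $p$-adic completion of $O_E((t))$, they therefore have Frobenius-stable lattices, with bases adapted to the unit root subobjects. Taking external products gives a decomposition $M\otimes\hat\cO=M_0\oplus M'$. Here $M_0$ is the sum of the external products of the unit root parts. It also gives a free lattice $\Lambda'\subset M'$ which is stable under $\Psi_1$ and $\Psi_2$ modulo $M_0$.

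The unit root parts correspond to the local Galois representations $V_{-a_i}$ and $V_{b_i}^*$. The lattice $\cL$ is stable under the Galois group in each variable separately. So Galois descent, modulo each power of $p$, turns it into a finite projective $\hat\cO$-lattice $\Lambda_0\subset M_0$, stable under $\Psi_1$ and $\Psi_2$. For large $r$, the lattice $\Lambda_0\oplus p^r\Lambda'$ is then stable under both.

Consider the linear forms on $M$ with coefficients in $\cO[1/p]$ which are integral on this lattice. They form an $\cO$-module lying between two $p$-power multiples of the standard one. So this module is finitely generated, and its completion is the dual lattice. Choose a list $\lambda$ of generators with coefficients in $O_E[[t_1,t_2]][1/p]$, and define
\[
\ff_{j,m}=\lambda(T_{j,m}).
\]
Property (3) is clear.

Stability gives $\lambda\circ\Psi_i=P_i\cdot(\varphi_i\circ\lambda)$ with matrices $P_i$ over $\hat\cO$. We may take $P_i$ over $\cO$. Indeed, the $\cO$-span of the $\varphi_i$-transforms of the generators contains a $p$-power multiple of the standard module, and this absorbs the error in a close approximation of $P_i$. A fixed element of $\cO$ has Gauss valuation at least $-O(r_1+r_2)$. This proves (1).

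\emph{Leading terms.} Let $K_s\supset K$ be an algebraic closure of $\F_Q((t))$, and let $R=K_s[[x^{1/p^\infty}]]$. Put $W_E(R)=W(R)\otimes_{W(\F_Q)}O_E$. Map $\hat\cO$ to $W_E(R)$ by $t_1\mapsto[t]$ and $t_2\mapsto[t+x]$. Then $z=t_2-t_1$ maps to $[x]$ modulo $p$. So for small irrational $v$, this substitution preserves the valuation and the leading term of an admissible vector.

In the Dieudonn\'e--Manin trivializations, $T$ becomes $\e(x)$ and $\Lambda_0$ becomes $\cL\otimes W_E(R)$. Let $\varphi_Q=\varphi^{2f}$. The block of $\e(x)$ in $\Hom(V_{b'},V_{-a'})$ is an eigenvector of $\varphi_Q$ with eigenvalue $p^{a'+b'}$. Hence $T_{j+m,m}$ is obtained from $\varphi_Q^m(T_{j,0})$ by multiplying each block outside the corners by an element divisible by $p^{m/e}$. It follows that
\[
\ff_{j+m,m}=P\,\varphi_Q^m(\beta_j)+\ff',\qquad\val_{v/Q^m}(\ff')\ge m/e-O(1).
\]
Here $P$ is the matrix of $\lambda$ on $\cL$. It is a fixed matrix over $W_E(R)$, and it has a left inverse because $\Lambda_0$ is a direct summand of the lattice.

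Let $p^r[\alpha][x]^n$ be the leading term of $\beta_j$ at $v$. For large $m$, the leading term of $\ff_{j+m,m}$ at $v/Q^m$ is then
\[
p^r\,[\bar P\alpha^{Q^m}]\,[x]^{Q^mn},
\]
where $\bar P$ is a fixed injective matrix over $K_s$. The $t$-adic order of $\bar P\alpha^{Q^m}$ is $Q^mo_s+O(1)$. All estimates are uniform for $v$ in a compact set, which proves (2).

This order is nonnegative, because the entries of $\ff_{j+m,m}$ are power series. Letting $m\to\infty$ gives $o_s\ge0$. The construction of $\lambda$ and the computation of leading terms used only the explicit formula for $T_{j,m}$, and not the partial Frobenii. So they apply at any $c\in C(k)$, with $\F_Q$ replaced by $k$, and give $o_c\ge0$. \qed

\end{document}
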